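\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{lemm}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[subsubsection]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbf C}}
\def\P{{\mathbf P}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\E{{\mathbb E}}
\def\dd{\,\mathrm d}
\let\eps\varepsilon
\let\leq\leqslant
\let\geq\geqslant
\def\abs#1{\lvert #1\rvert}
\def\norm#1{\lVert #1\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Prob}{Prob}

\title[Integral points over finitely generated rings]{Integral points of bounded height \\ on complete intersections \\ over finitely generated rings}
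\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula for the number of solutions of bounded height of systems of forms in many variables over $\Z[t_1,\dots,t_d]$, and over arithmetic varieties of any dimension. The number of variables does not depend on the degree of the solutions.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the distribution of solutions of polynomial equations over a ring such as $\Z[t_1,\dots,t_d]$ or, more generally, over the ring of sections of a line bundle on an arithmetic variety.

Over number fields, Manin's conjecture~\cite{fmt} describes the number of rational points of bounded height on a Fano variety. Chambert-Loir and Tschinkel~\cite{clt} carried its framework over to \emph{integral} points. They showed that on partial equivariant compactifications of vector groups the number of such points is asymptotic to an adelic volume. For recent progress on rational points of varieties with a group action, see~\cite{ttt}. Without a group action, the basic result of this kind is Birch's theorem~\cite{birch62} on complete intersections of large dimension. Skinner~\cite{skinner} extended it to all number fields, with a number of variables independent of the field.

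Integral points make sense over every finitely generated ring, and heights are available in that generality~\cite{moriwaki}. We show that the principle ``number of points $\sim$ product of local densities'' persists there, by proving Birch's theorem over arithmetic varieties of arbitrary dimension.

The data are:
\begin{itemize}
\item a flat projective $\Z$-scheme~$\mathscr Y$ whose generic fiber~$Y$ is smooth of pure dimension $d\geq1$;
\item a line bundle~$\mathscr L$ on~$\mathscr Y$, ample on~$Y$, and the lattices $V_m=\mathrm H^0(\mathscr Y,\mathscr L^m)$;
\item forms $F_1,\dots,F_R$ of degree $D\geq2$ in $N$ variables, with coefficients in~$V_e$ for some $e\geq0$.
\end{itemize}
Every finitely generated field of transcendence degree~$d$ over~$\Q$ is the function field of such a scheme. For $\mathscr Y=\P^d_\Z$ and $\mathscr L=\mathscr O(1)$, the lattice $V_m$ consists of the polynomials of degree $\leq m$ in $\Z[t_1,\dots,t_d]$.

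Assume, for instance, that the $F_j$ define a smooth complete intersection in $Y\times\P^{N-1}$, and that $N$ exceeds an explicit bound which depends \emph{only} on $D$, $R$ and~$d$. Let $m$ be large and put
\[ n=N\rk V_m,\qquad r=R\rk V_{Dm+e}. \]
Theorem~\ref{theo.main} states that, for a smooth weight~$w$ with compact support,
\[ \sum_{\substack{x\in V_m^N\\ F(x)=f}} w(x/P)
=\mathfrak J_w(f/P^D)\prod_p\sigma_p(f)\cdot P^{n-Dr}+\mathrm O(P^{n-Dr-\delta}), \]
uniformly in $f\in V_{Dm+e}^R$. Here $\delta>0$, and $\mathfrak J_w$ and $\sigma_p$ are the real and $p$-adic densities of solutions. For $F=x_1^D+\dots+x_N^D$, this is an asymptotic formula in Waring's problem for integer polynomials in $d$ variables.

The case $f=0$ counts the morphisms from~$Y$ to a smooth complete intersection~$X$ which pull back $\mathscr O(1)$ to~$\mathscr L^m$ and have bounded height (Corollary~\ref{coro.sections}). The exponent is the one predicted by Manin's conjecture for the space of these morphisms. As $m\to\infty$,
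\[ n-Dr\sim (N-RD^{d+1})\rk V_m , \]
and $N-RD^{d+1}$ is the coefficient of $(d+1)!\,\mathrm{ch}_{d+1}(T_X)$. Thus the role of the anticanonical class passes to a higher Chern character, as in the theory of higher Fano manifolds~\cite{djs}. In large dimension, the leading constant is positive whenever $D$ is odd (Proposition~\ref{prop.positive}).

One may view $F(x)=f$ as a system of $r$ equations in $n$ unknowns over~$\Z$. However, the linear span of its forms contains forms of very small rank, namely $x\mapsto F_j(x(y))$ for $y\in Y(\C)$, which involve only $N$ variables. The rank hypotheses of Birch~\cite{birch62} and of Rydin Myerson~\cite{myerson} therefore force $N$ to grow with~$m$. Maps of degree one, that is, linear subspaces, were counted by Brandes~\cite{brandes}. For curves over \emph{finite} fields, bounds independent of the degree are known, see~\cite{bv,haseliu}; that problem involves no archimedean height.

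\bigskip

The proof uses the circle method. Its main point is the sharp mean value estimate
\[ \int_{[0,1]^r}\abs{P^{-n}S(\alpha)}^{1/2}\dd\alpha\ll P^{-Dr+\eps} \]
for the exponential sum~$S(\alpha)$ attached to the system. Since the exponent is smaller than~$1$, an arbitrarily small pointwise saving then disposes of the minor arcs.

Weyl differencing and a restriction argument reduce this estimate to a statement about the product of $D$ random sections. The restriction step is an archimedean form of the monotonicity of analytic rank, see~\cite{lovett}. Positivity and an induction on~$D$ reduce further to the multiplication of \emph{two} sections.

The bilinear problem concerns expanding translates of an orbit of a vector group in the space of lattices, and is treated in Section~\ref{sec.bilinear}. We use the height functions of Eskin, Margulis and Mozes~\cite{emm}, which were applied to the exponential sums of a single quadratic form in~\cite{bghm}. We derive the required integral inequality, with the exact exponent, from a volume inequality for the bilinear map. For the multiplication of sections, that inequality follows from Bergman kernel asymptotics and from a theorem of Finski~\cite{finski}. Its exponents stay bounded as $m\to\infty$, which is why $N$ can be taken independent of~$m$ and of~$Y$.

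We have not optimized the number of variables. The error term is not uniform in~$m$, so we do not count the solutions of all degrees at once.

\section{Bilinear theory}
\label{sec.bilinear}

\subsection{Lattices and Gaussian averages}

We put $\psi(t)=\exp(2\pi\mathrm it)$. For $\zeta\in\R^n$, we write $\abs\zeta$ for the euclidean norm and $\norm\zeta$ for the distance to~$\Z^n$.

For a lattice $\Lambda\subset\R^\nu$, let
\[ \hgt(\Lambda)=\max_\Delta\covol(\Delta)^{-1}, \]
where $\Delta$ runs over the subgroups of~$\Lambda$, and the zero subgroup has covolume~$1$. Counting by means of successive minima gives
\begin{equation}\label{eq.count}
\#\{v\in\Lambda\,;\,\abs v\leq\rho\}\ll_\nu\rho^\nu\hgt(\Lambda)\qquad(\rho\geq1).
\end{equation}
We shall also use the classical inequality
\begin{equation}\label{eq.submod}
\covol(\Delta\cap\Delta')\covol(\Delta+\Delta')\leq\covol(\Delta)\covol(\Delta').
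\end{equation}

A random vector $x\in\Z^n$ is \emph{Gaussian of width} $P\geq1$ if its law is proportional to $\exp(-\pi\abs x^2/P^2)$. By Poisson summation, its characteristic function is positive:
\begin{equation}\label{eq.gauss}
\E\,\psi(\langle\zeta,x\rangle)
=\frac{\sum_{y\in\Z^n}\exp(-\pi P^2\abs{\zeta-y}^2)}{\sum_{y\in\Z^n}\exp(-\pi P^2\abs y^2)}
\asymp_n\exp(-\pi P^2\norm\zeta^2).
\end{equation}

\begin{lemm}\label{lemm.restrict}
Let $A\colon\Z^{n'}\to\Z^n$ be a linear map of operator norm $\leq C$. Let $x\in\Z^n$ and $h\in\Z^{n'}$ be Gaussian of widths $P$ and $P'$, with $CP'\leq P$. For any random vector $\zeta\in\R^n$ independent of $x$ and~$h$, one has
\[ 0\leq\E\,\psi(\langle\zeta,x\rangle)\ll_{n,n'}\E\,\psi(\langle\zeta,Ah\rangle). \]
\end{lemm}

\begin{proof}
Since $A$ is integral, $\norm{A^{\mathrm t}\zeta}\leq C\norm\zeta$. Apply~\eqref{eq.gauss} for each value of~$\zeta$ and take the average.
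\end{proof}

\subsection{Translates of a linear subspace}
\label{sec.subspace}

Let $\mu\colon\Z^{n_1}\times\Z^{n_2}\to\Z^r$ be a bilinear map. We say that $\mu$ has \emph{type} $(\lambda_1,\lambda_2)$, where $\lambda_1,\lambda_2>0$, if
\begin{multline}\label{eq.type}
\vol\{\beta\in\R^r\,;\,\abs{\langle\beta,\mu(x,y)\rangle}\leq1\text{ for all }x\in\mathscr E_1,\ y\in\mathscr E_2\}\\
\ll\vol(\mathscr E_1)^{-\lambda_1}\vol(\mathscr E_2)^{-\lambda_2},
\end{multline}
uniformly for symmetric convex bodies $\mathscr E_i\subset\R^{n_i}$ contained in a fixed bounded set. This property does not depend on the choice of norms. By John's theorem, it suffices to check it for ellipsoids contained in the unit balls.

For the rest of this section, $\mu$ has type $(\lambda_1,\lambda_2)$, and we fix positive real numbers $\theta_1,\theta_2,c$ such that
\[ \theta_1+\theta_2=1,\qquad c\geq\max(\lambda_1/\theta_1,\lambda_2/\theta_2). \]
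For $\beta\in\R^r$, define $M_\beta\colon\R^{n_1}\to\R^{n_2}$ by $\langle M_\beta x,y\rangle=\langle\beta,\mu(x,y)\rangle$. Put $\nu=n_1+n_2$ and consider the automorphisms
\[ u_\beta(x,y)=(x,y+M_\beta x),\qquad a_\tau(x,y)=(\tau^{-\theta_1}x,\tau^{\theta_2}y) \]
of~$\R^\nu$. They satisfy $u_\beta a_\tau=a_\tau u_{\beta/\tau}$. If $g$ is an automorphism and $U$ a subspace of~$\R^\nu$, we denote by $\abs g_U$ the factor by which $g$ multiplies volumes in~$U$; it equals~$1$ if $U=0$.

\begin{prop}\label{prop.local}
Uniformly for all subspaces $U\subset\R^\nu$ and all $\tau\geq2$,
\[ \int_{[0,1]^r}\big(\tau^{\theta_1n_1}\abs{a_\tau u_\beta}_U\big)^{-c}\dd\beta\ll\tau^{-r}(\log\tau)^{n_2}. \]
\end{prop}

\begin{proof}
Let $k=\dim U$. Let $p\colon U\to\R^{n_1}$ be the first projection, and let $A_\beta\colon U\to\R^{n_2}$ be the map $(x,y)\mapsto y+M_\beta x$. For $\beta\in[0,1]^r$ and $v\in U$,
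\begin{equation}\label{eq.norms}
\abs v\asymp\abs{pv}+\abs{A_\beta v},\qquad
\abs{a_\tau u_\beta v}\asymp\tau^{-\theta_1}\big(\abs v+\tau\abs{A_\beta v}\big).
\end{equation}
Let $\sigma_1(\beta)\geq\sigma_2(\beta)\geq\cdots$ be the singular values of~$A_\beta$, with $\sigma_i=0$ for $i>\min(k,n_2)$. They are bounded. The cube $[0,1]^r$ is therefore the union of $\mathrm O((\log\tau)^{n_2})$ sets
\[ \Omega_t=\{\beta\,;\,t_i\leq\max(1,\tau\sigma_i(\beta))<2t_i\text{ for all }i\}, \]
where $t_i\in\{1,2,4,\dots\}$. Put
\[ \Pi_2=\prod_i t_i,\qquad\Pi_1=\tau^{n_1-k}\Pi_2. \]
By~\eqref{eq.norms}, we have on~$\Omega_t$
\[ \tau^{\theta_1n_1}\abs{a_\tau u_\beta}_U\asymp\tau^{\theta_1(n_1-k)}\Pi_2=\Pi_1^{\theta_1}\Pi_2^{\theta_2}. \]
Since $\Pi_2\geq1$ and $c\theta_i\geq\lambda_i$, it suffices to prove that
\begin{equation}\label{eq.claim}
\Pi_1\gg1\quad\text{and}\quad\vol(\Omega_t)\ll\tau^{-r}\Pi_1^{\lambda_1}\Pi_2^{\lambda_2}
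\end{equation}
whenever $\Omega_t$ has positive measure.

\medskip
\emph{A map with bounded image.}
Identify $U$ with~$\R^k$ by an orthonormal basis. Choose a singular value decomposition
\[ A_\beta=\kappa_1(\beta)\Sigma(\beta)\kappa_2(\beta), \]
with $\kappa_1,\kappa_2$ orthogonal, which depends semialgebraically on $\beta$ and on that basis. Define on~$\Omega_t$
\[ \phi(\beta)=\big(\beta,\ \kappa_1(\beta),\ \kappa_2(\beta),\ (\tau\sigma_i(\beta)/t_i)_{i\leq n_2}\big). \]
This map is injective, and it is of class~$\mathscr C^1$ on an open subset of full measure. Its image has dimension $\leq r$ and lies in a fixed ball. It belongs to a fixed semialgebraic family, whose parameters are the basis of~$U$, the number~$\tau$ and the~$t_i$. By the Cauchy--Crofton formula, the $r$-dimensional measure of such a set is $\mathrm O(1)$; see~\cite[Chapter~5]{yc}.

The Jacobian of~$\phi$ at~$\beta$ is a constant multiple of $\vol(K_\beta)^{-1}$, where
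\[ K_\beta=\{\xi\in\R^r\,;\,\abs{\mathrm d\phi_\beta(\xi)}\leq1\}. \]
The area formula thus gives
\begin{equation}\label{eq.area}
\int_{\Omega_t}\vol(K_\beta)^{-1}\dd\beta\ll1.
\end{equation}

\medskip
\emph{The volume of~$K_\beta$.}
Let $\xi\in K_\beta$, so that $\abs\xi\leq1$. Denote differentiation along~$\xi$ by a dot. Then $\dot A=M_\xi p$, and
\[ \kappa_1^{-1}\dot A\kappa_2^{-1}=\kappa_1^{-1}\dot\kappa_1\Sigma+\dot\Sigma+\Sigma\dot\kappa_2\kappa_2^{-1}. \]
The $(i,j)$ entry of this matrix is $\mathrm O(\max(t_i,t_j)/\tau)$, hence $\mathrm O(t_it_j/\tau)$.

Let $\mathscr E\subset U$ be the ellipsoid with semi-axes $\kappa_2^{-1}\mathbf e_j/t_j$, and let $\mathscr E_2\subset\R^{n_2}$ be the ellipsoid with semi-axes $\kappa_1\mathbf e_i/t_i$, the $\mathbf e_i$ being the standard basis vectors. Both have volume $\asymp\Pi_2^{-1}$. Let $\mathscr E_1\subset\R^{n_1}$ be the sum of $p(\mathscr E)$ and of the ball of radius~$1/\tau$. The bound on the entries, together with $\abs\xi\leq1$, shows that
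\[ \abs{\langle\xi,\mu(x,y)\rangle}\ll1/\tau\qquad(x\in\mathscr E_1,\ y\in\mathscr E_2). \]
By~\eqref{eq.type},
\begin{equation}\label{eq.K}
\vol(K_\beta)\ll\tau^{-r}\vol(\mathscr E_1)^{-\lambda_1}\Pi_2^{\lambda_2}.
\end{equation}

A maximal $(1/\tau)$-separated subset of~$\mathscr E$ has $\gg\tau^k/\Pi_2$ elements. Moreover, $\abs{A_\beta v}\ll1/\tau$ on~$\mathscr E$. By~\eqref{eq.norms}, two points of~$\mathscr E$ whose projections are within $2/\tau$ of each other are at distance $\mathrm O(1/\tau)$. Hence the balls of radius~$1/\tau$ around the projections of our separated points have bounded overlap, and
\[ \vol(\mathscr E_1)\gg\tau^{k-n_1}/\Pi_2=\Pi_1^{-1}. \]
Since $\mathscr E_1$ is bounded, this gives $\Pi_1\gg1$. Combined with \eqref{eq.area} and~\eqref{eq.K}, it also gives the second inequality in~\eqref{eq.claim}.
\end{proof}

\subsection{Mean values of heights of lattices}

For $T\geq1$ and $\alpha\in\R^r$, let
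\[ \Lambda_T(\alpha)=a_Tu_\alpha\Z^\nu. \]
This lattice depends only on the class of~$\alpha$ modulo~$\Z^r$.

\begin{prop}\label{prop.bilinear}
For every $\eps>0$,
\[ \int_{[0,1]^r}\big(T^{-\theta_1n_1}\hgt(\Lambda_T(\alpha))\big)^c\dd\alpha\ll_\eps T^{-r+\eps}. \]
\end{prop}

\begin{proof}
We adapt the method of~\cite{emm}. Fix a large~$\tau$. Choose $\omega>1$ such that $\omega^{-1}\leq\abs{a_\tau u_\beta}_U\leq\omega$ for all~$U$ and all $\beta\in[0,1]^r$. For a subgroup~$\Delta$ of rank~$k$ in a lattice~$\Lambda$, put
\[ \varphi(\Delta)=\omega^{-3k(\nu-k)}\covol(\Delta)^{-1},\qquad H(\Lambda)=\max_\Delta\varphi(\Delta). \]
Then $H\asymp_\tau\hgt$.

Call a primitive subgroup~$\Delta$ \emph{relevant} if $\varphi(\Delta)\geq\omega^{-2}H(\Lambda)$. There is at most one relevant subgroup of each rank. Indeed, let $\Delta\neq\Delta'$ be relevant of rank~$k$. Their intersection and their sum have ranks $k-j$ and $k+j$, with $j\geq1$. By~\eqref{eq.submod},
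\[ H(\Lambda)^2\geq\varphi(\Delta\cap\Delta')\varphi(\Delta+\Delta')\geq\omega^{6j^2}\varphi(\Delta)\varphi(\Delta')\geq\omega^2H(\Lambda)^2, \]
which is absurd.

By the choice of~$\omega$, the maximum defining $H(a_\tau u_\beta\Lambda)$ is attained at the image of a relevant subgroup. Consequently,
\[ H(a_\tau u_\beta\Lambda)^c\leq H(\Lambda)^c\sum_{\Delta\text{ relevant}}\abs{a_\tau u_\beta}_{\Delta\otimes\R}^{-c}. \]
The sum has at most $\nu+1$ terms. If $\tau$ is large enough in terms of~$\eps$, Proposition~\ref{prop.local} gives, for every lattice~$\Lambda$,
\[ \int_{[0,1]^r}H(a_\tau u_\beta\Lambda)^c\dd\beta\leq\tau^{c\theta_1n_1-r+\eps}H(\Lambda)^c. \]

Iterate this inequality $J$ times, starting from~$\Z^\nu$. We have
\[ a_\tau u_{\beta_J}\cdots a_\tau u_{\beta_1}=a_{\tau^J}u_\alpha,\qquad\alpha=\beta_1+\beta_2/\tau+\dots+\beta_J/\tau^{J-1}, \]
and $\alpha$ is uniformly distributed modulo~$\Z^r$, because $\beta_1$ is. This proves the proposition for $T=\tau^J$. The general case follows, since multiplying $T$ by a bounded factor changes the height by a bounded factor.
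\end{proof}

\section{Complete intersections over arithmetic varieties}

We now apply the bilinear theory to the multiplication of sections, and deduce the asymptotic formula.

\subsection{Setup and notation}

\subsubsection{The base}
Let $\mathscr Y$, $Y$, $d$, $\mathscr L$ and $V_m$ be as in the introduction, and let $L$ be the restriction of~$\mathscr L$ to~$Y$. We do not assume that $Y$ is geometrically connected, so varieties over number fields are allowed. We choose a basis of each~$V_m$, and identify $V_m$ and its dual with a standard lattice.

From now on, implied constants may depend on all the data, including $m$ and~$\eps$. They never depend on $P$, $\alpha$ or~$f$.

\subsubsection{The equations}
The forms $F_1,\dots,F_R$ define a polynomial map
\[ \Phi\colon\Z^n=V_m^N\longrightarrow V_{Dm+e}^R=\Z^r, \]
homogeneous of degree~$D$. Let $\Gamma_j$ be the symmetric $D$-linear form such that $\Gamma_j(x,\dots,x)=D!\,F_j(x)$, and let $\Gamma=(\Gamma_1,\dots,\Gamma_R)$.

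For $y\in Y(\C)$, a trivialization of~$L_y$ turns $F_j$ into a complex form~$F_{j,y}$. We define $\mathfrak b(F)$ as the minimum, over all $y\in Y(\C)$ and all nonzero $(c_j)\in\C^R$, of the codimension in~$\C^N$ of
\begin{equation}\label{eq.sing}
\Big\{x\in\C^N\,;\,\sum_jc_j\nabla F_{j,y}(x)=0\Big\}.
\end{equation}
Put
\[ s_1=1,\qquad s_j=(j^{d+1}+1)s_{j-1},\qquad K=2^DRs_D. \]
Our standing hypothesis is
\begin{equation}\label{eq.hyp}
\mathfrak b(F)\geq RK^{D-1}+d.
\end{equation}

\begin{lemm}\label{lemm.smooth}
If the $F_j$ define a smooth subscheme of codimension~$R$ in $Y\times\P^{N-1}$, then $\mathfrak b(F)>N-R-d$.
\end{lemm}

\begin{proof}
Suppose that the cone~\eqref{eq.sing} has dimension $\geq R+d$ and, say, $c_1\neq0$. It then contains a point $x\neq0$ at which $F_{2,y},\dots,F_{R,y}$ vanish, as well as the $d$ derivatives of $\sum c_jF_j$ along~$Y$ at~$y$. By Euler's identity, $F_{1,y}(x)=0$ too. Thus $(y,x)$ lies on the subscheme and the Jacobian matrix has rank $<R$ there, a contradiction.
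\end{proof}

We shall twice use the following consequence of the affine dimension theorem. If $Z$ is a closed cone in a complex vector space and $W$ is a linear subspace, then the codimension of~$Z$ is at least the codimension of $Z\cap W$ in~$W$. Indeed, every component of~$Z$ meets~$W$ at the origin.

\subsubsection{Counting functions and exponential sums}
Fix $w\in\mathscr C_c^\infty(\R^n)$ and a periodic function $\chi\colon\Z^n\to\C$. For $P\geq2$, $f\in\Z^r$ and $\alpha\in\R^r$, set
\begin{align*}
\mathscr N(P;f)&=\sum_{\Phi(x)=f}\chi(x)w(x/P),\\
S(\alpha)&=\sum_{x\in\Z^n}\chi(x)w(x/P)\psi(\langle\alpha,\Phi(x)\rangle).
\end{align*}
Then
\begin{equation}\label{eq.circle}
\mathscr N(P;f)=\int_{[0,1]^r}S(\alpha)\psi(-\langle\alpha,f\rangle)\dd\alpha.
\end{equation}
We also put
\[ S^*(\alpha)=\sup_{\xi\in\R^n}\Big|\sum_{x\in\Z^n}w(x/P)\psi\big(\langle\alpha,\Phi(x)\rangle+\langle\xi,x\rangle\big)\Big|. \]
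Expanding $\chi$ in additive characters, one sees that $S(\alpha)\ll S^*(\alpha)$.

\subsection{Products of sections}

Endow $L$ with a smooth hermitian metric of positive curvature, invariant under complex conjugation. Give $V_k\otimes\R$ the $\mathrm L^2$-norm for the volume form $c_1(L)^d/d!$ on~$Y(\C)$. We use two known facts.
\begin{enumerate}
\item[(a)] (Tian~\cite{tian}, Bouche~\cite{bouche}.) If $(t_i)$ is an orthonormal basis of $V_l\otimes\R$, then $l^{-d}\sum\abs{t_i}^2$ converges to~$1$ uniformly on~$Y(\C)$, as $l\to\infty$.
\item[(b)] (Finski~\cite{finski}.) For large $k$ and~$l$, the multiplication map
\[ \mu\colon(V_k\otimes\R)\otimes(V_l\otimes\R)\to V_{k+l}\otimes\R \]
is surjective. Once its kernel is factored out, it is asymptotically an isometry, up to a normalization which depends only on $k$, $l$ and~$d$. In other words, there are numbers $c_{k,l}>0$ such that $\mu\mu^*/c_{k,l}-\mathrm{Id}$ tends to~$0$ in operator norm as $k,l\to\infty$.
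\end{enumerate}
These results are applied on each connected component of~$Y(\C)$. For $Y=\P^d$ with the Fubini--Study metric, both follow from unitary invariance and Schur's lemma.

\begin{lemm}\label{lemm.type}
Let $\eps>0$. For all large $k$ and~$l$, the multiplication $V_k\times V_l\to V_{k+l}$ has type $(\lambda_1,\lambda_2)$, where
\[ \lambda_1=(1+\eps)\frac{\rk V_{k+l}}{\rk V_k},\qquad\lambda_2=(1+\eps)\frac{\rk V_{k+l}}{\rk V_l}. \]
\end{lemm}

\begin{proof}
Let $\Pi=\mu^*(\mu\mu^*)^{-1}\mu$ be the orthogonal projection onto the image~$W$ of~$\mu^*$. Let $\rho_1$ and $\rho_2$ be its partial traces. Thus $\rho_1$ is the symmetric endomorphism of $V_k\otimes\R$ such that
\[ \langle\rho_1s,s\rangle=\sum_i\langle\Pi(s\otimes t_i),s\otimes t_i\rangle. \]
By (b) and then (a), uniformly in~$s$,
\[ \langle\rho_1s,s\rangle=\frac{1+\mathrm o(1)}{c_{k,l}}\int_{Y(\C)}\abs s^2\sum_i\abs{t_i}^2=(1+\mathrm o(1))\frac{l^d}{c_{k,l}}\langle s,s\rangle. \]
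Hence the eigenvalues of~$\rho_1$ are asymptotically equal. Their sum is $\Tr\Pi=\rk V_{k+l}$, so they are at most~$\lambda_1$. In the same way, the eigenvalues of~$\rho_2$ are at most~$\lambda_2$.

Let $\mathscr E_i$ be the image of the unit ball under a symmetric endomorphism~$g_i$ with $0<g_i\leq\mathrm{Id}$, and put $A=g_1^2\otimes g_2^2$. Operator norms and Hilbert--Schmidt norms are equivalent. The set in~\eqref{eq.type} is therefore comparable to the ellipsoid $\langle A\mu^*\beta,\mu^*\beta\rangle\leq1$. Its volume is $\asymp\det(A_W)^{-1/2}$, where $A_W$ is the endomorphism $\Pi A$ of~$W$.

Let $(v_i)$ be an orthonormal basis of~$W$ consisting of eigenvectors of~$A_W$. By concavity of the logarithm,
\begin{align*}
\log\det A_W&=\sum_i\log\langle Av_i,v_i\rangle\geq\sum_i\langle(\log A)v_i,v_i\rangle=\Tr(\Pi\log A)\\
&=2\Tr(\rho_1\log g_1)+2\Tr(\rho_2\log g_2)\\
&\geq2\lambda_1\log\det g_1+2\lambda_2\log\det g_2.
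\end{align*}
The last step uses $\log g_i\leq0$. This proves~\eqref{eq.type}.
\end{proof}

Let $h_1\in V_{m+e}$ and $h_2,\dots,h_D\in V_m$ be independent Gaussian vectors of width~$P$. For $1\leq j\leq D$, put $r_j=\rk V_{jm+e}$ and
\[ b_j(\alpha;P)=\E\,\psi(\langle\alpha,h_1\cdots h_j\rangle),\qquad\alpha\in\R^{r_j}. \]
By~\eqref{eq.gauss}, this function is nonnegative.

\begin{prop}\label{prop.products}
If $m$ is large enough, then for $1\leq j\leq D$ and every $\eps>0$,
\[ \int_{[0,1]^{r_j}}b_j(\alpha;P)^{s_j}\dd\alpha\ll P^{-jr_j+\eps}. \]
\end{prop}

\begin{proof}
For $j=1$, the integral is $\Prob(h_1=0)\ll P^{-r_1}$. Let $j\geq2$ and assume the result for $j-1$. Put $s=s_{j-1}$.

Let $G$ be the sum of $s$ independent copies of $h_1\cdots h_{j-1}$, independent of~$h_j$. Its characteristic function is $b_{j-1}^s$. By Fourier inversion and the induction hypothesis,
\begin{equation}\label{eq.atoms}
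\Prob(G=g)\ll P^{-(j-1)r_{j-1}+\eps}\qquad\text{for all }g\in V_{(j-1)m+e}.
\end{equation}
Moreover, the probability that $\abs G>P^{j-1+\eps}$ decays faster than any power of~$P$.

The conditional expectation of $\psi(\langle\alpha,h_1\cdots h_j\rangle)$ given~$h_j$ is a value of~$b_{j-1}$, so it is nonnegative. Its $s$th power is the conditional expectation of $\psi(\langle\alpha,Gh_j\rangle)$. Jensen's inequality yields
\[ b_j(\alpha;P)^s\leq\E\,\psi(\langle\alpha,Gh_j\rangle). \]

We now use the notation of Section~\ref{sec.bilinear} for the multiplication
\[ \mu\colon V_{(j-1)m+e}\times V_m\to V_{jm+e}, \]
with
\[ \theta_1=(j-1)/j,\qquad\theta_2=1/j,\qquad T=P^j,\qquad c=j^{d+1}+1. \]
As $m\to\infty$, the two ratios of ranks in Lemma~\ref{lemm.type} tend to $(j/(j-1))^d$ and $j^d$. Hence the condition $c\geq\max(\lambda_1/\theta_1,\lambda_2/\theta_2)$ is satisfied for large~$m$.

Average first over~$h_j$, using~\eqref{eq.gauss}, and then over~$G$, using~\eqref{eq.atoms}. Up to a term which decays faster than any power of~$P$, we find that $b_j(\alpha;P)^s$ is
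\[ \ll P^{-(j-1)r_{j-1}+\eps}\,\#\{g\,;\,\abs g\leq P^{j-1+\eps},\ \norm{M_\alpha g}\leq P^{-1+\eps}\}. \]
Distinct such~$g$ give distinct vectors of length $\mathrm O(P^\eps)$ in $\Lambda_T(\alpha)$. By~\eqref{eq.count}, and since heights are at least~$1$,
\[ b_j(\alpha;P)^s\ll P^{(\nu+1)\eps}\,T^{-\theta_1n_1}\hgt(\Lambda_T(\alpha)). \]
It remains to raise this to the power~$c$ and to apply Proposition~\ref{prop.bilinear}, because $cs=s_j$ and $\eps$ is arbitrary.
\end{proof}

\subsection{The exponential sums (mean values)}

Divide $\{1,\dots,K\}$ into subsets $I_1,\dots,I_R$, each with $2^Ds_D$ elements.

\begin{lemm}\label{lemm.diagonal}
For all large~$m$, there are an integer $q_0\geq1$ and $\Z$-linear maps
\[ A_1\colon V_{m+e}^K\to V_m^N,\qquad A_i\colon V_m^K\to V_m^N\quad(2\leq i\leq D) \]
such that, for $1\leq j\leq R$ and all $\mathbf h_i=(h_{i,1},\dots,h_{i,K})$,
\[ \Gamma_j(A_1\mathbf h_1,\dots,A_D\mathbf h_D)=q_0\sum_{l\in I_j}h_{1,l}\cdots h_{D,l}. \]
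\end{lemm}

\begin{proof}
We first look for vectors $v_{i,l}\in\Z^N$, for $2\leq i\leq D$ and $1\leq l\leq K$, such that the $J=RK^{D-1}$ linear forms
\begin{equation}\label{eq.forms}
\Gamma_{j,y}(\,\cdot\,,v_{2,l_2},\dots,v_{D,l_D})
\end{equation}
are linearly independent for \emph{every} $y\in Y(\C)$.

Fix $y$ and a nonzero family of coefficients $(c_{j,l_2,\dots,l_D})$. The complex families $(v_{i,l})$ for which the corresponding combination vanishes form a closed cone~$Z$. Choose $(l_2,\dots,l_D)$ such that some $c_{j,l_2,\dots,l_D}$ is nonzero. Let $W\simeq\C^N$ be the subspace on which $v_{2,l_2}=\dots=v_{D,l_D}$ and all the other vectors vanish. Then $Z\cap W$ is a set of the form~\eqref{eq.sing}, so that $Z$ has codimension at least~$\mathfrak b(F)$.

The point~$y$ and the line spanned by the coefficients vary in a variety of dimension $d+J-1$, which is smaller than $\mathfrak b(F)$ by~\eqref{eq.hyp}. The union of the cones~$Z$ is therefore not Zariski dense, and we can choose an integral family outside of it.

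The forms~\eqref{eq.forms} now define a surjective morphism of vector bundles $\mathscr O_Y^{\oplus N}\to(L^e)^{\oplus J}$. By Serre's vanishing theorem, it induces a surjection $V_m^N\otimes\Q\to V_{m+e}^J\otimes\Q$ for large~$m$. Take a linear section and clear its denominators. This gives $q_0$ and~$A_1$ such that
\[ \Gamma_j(A_1\mathbf h_1,v_{2,l_2},\dots,v_{D,l_D})=
\begin{cases}q_0h_{1,l}&\text{if $l_2=\dots=l_D=l\in I_j$,}\\0&\text{otherwise.}\end{cases} \]
For $i\geq2$, we set $A_i\mathbf h_i=\sum_lh_{i,l}v_{i,l}$.
\end{proof}

From now on, $m$ is so large that Proposition~\ref{prop.products} and Lemma~\ref{lemm.diagonal} hold, and that the products $h_1\cdots h_D$ span $V_{Dm+e}\otimes\Q$. By Lemma~\ref{lemm.diagonal}, the values of~$\Gamma$ then span~$\Q^r$. By polarization, so do the values of~$\Phi$.

\begin{prop}\label{prop.mean}
For every $\eps>0$,
\[ \int_{[0,1]^r}\big(P^{-n}S^*(\alpha)\big)^{1/2}\dd\alpha\ll P^{-Dr+\eps}. \]
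\end{prop}

\begin{proof}
For $x_2,\dots,x_D\in\Z^n$, let $\zeta=\zeta(x_2,\dots,x_D)\in\R^n$ represent the linear form $\langle\alpha,\Gamma(\,\cdot\,,x_2,\dots,x_D)\rangle$. Apply Weyl differencing $D-1$ times. The linear phase $\langle\xi,x\rangle$ disappears at the first step, and we obtain
\[ \big(P^{-n}S^*(\alpha)\big)^{2^{D-1}}\ll P^{-Dn}\sum_{\abs{x_2},\dots,\abs{x_D}\ll P}\Big|\sum_x\tilde w(x/P)\psi(\langle\zeta,x\rangle)\Big|. \]
Here $\tilde w$ is a product of translates of $w$ and~$\bar w$, and stays in a bounded subset of $\mathscr C_c^\infty(\R^n)$.

By Poisson summation, the inner sum is $\mathrm O(P^n)$, and it is $\mathrm O(P^{-A})$ for every~$A$ unless $\norm\zeta\leq P^{-1+\eps}$. Let $x_1,\dots,x_D$ now be independent Gaussian vectors, the first of width $P^{1-\eps}$ and the others of width~$P$. Then~\eqref{eq.gauss} gives
\[ \big(P^{-n}S^*(\alpha)\big)^{2^{D-1}}\ll P^{-A}+\E\,\psi(\langle\alpha,\Gamma(x_1,\dots,x_D)\rangle). \]

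We may assume that $\eps$ is small and $P$ is large. By Lemma~\ref{lemm.restrict}, applied to one variable after the other, we may replace $x_i$ by $A_i\mathbf h_i$, where the $\mathbf h_i$ are independent Gaussian vectors of width $P'=P^{1-2\eps}$. Their components $h_{i,l}$ are independent. By Lemma~\ref{lemm.diagonal}, the resulting expectation is
\[ \prod_{j=1}^Rb_D(q_0\alpha_j;P')^{2^Ds_D},\qquad\text{where }\alpha=(\alpha_1,\dots,\alpha_R). \]
Taking $2^D$th roots, we get, for every~$A$,
\[ \big(P^{-n}S^*(\alpha)\big)^{1/2}\ll P^{-A}+\prod_{j=1}^Rb_D(q_0\alpha_j;P')^{s_D}. \]
Multiplication by~$q_0$ preserves the Haar measure of the torus, and $r=Rr_D$. The result follows from Proposition~\ref{prop.products}, since $\eps$ is arbitrary.
\end{proof}

\subsection{The exponential sums (minor and major arcs)}

For $Q\geq1$, let $\mathfrak M(Q)\subset\R^r/\Z^r$ be the set of points $a/q+\gamma P^{-D}$, where $1\leq q\leq Q$, the vector $a\in(\Z/q\Z)^r$ is primitive, and $\abs\gamma\leq Q$.

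\begin{lemm}\label{lemm.minor}
For every $\eta>0$, there is $\delta>0$ such that $S^*(\alpha)\ll P^{n-\delta}$ for $\alpha\notin\mathfrak M(P^\eta)$.
\end{lemm}

\begin{proof}
Choose $z_1,\dots,z_r\in\Z^n$ such that the $\Phi(z_i)$ form a basis of~$\Q^r$, and let $\eta'>0$ be small. By Dirichlet's theorem, there are coprime integers $a_i,q_i$ with
\[ 1\leq q_i\leq P^{D-\eta'},\qquad\abs{q_i\langle\alpha,\Phi(z_i)\rangle-a_i}\leq P^{\eta'-D}. \]

Suppose that $q_i\leq P^{\eta'}$ for all~$i$. Then $\alpha$ is within $\mathrm O(P^{\eta'-D})$ of a rational point with denominator $\mathrm O(P^{r\eta'})$. If $\eta'<\eta/r$ and $P$ is large, this means that $\alpha\in\mathfrak M(P^\eta)$.

Hence some $q_i$ exceeds $P^{\eta'}$. Split $\Z^n$ into cosets of $\Z z_i$, of which $\mathrm O(P^{n-1})$ contribute to the sum. On each of them, the phase is a polynomial in one variable whose coefficient of degree~$D$ is $\langle\alpha,\Phi(z_i)\rangle$. By Weyl's inequality and partial summation, each coset contributes $\mathrm O(P^{1+\eps-\eta'/2^{D-1}})$.
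\end{proof}

Let $G_\chi(a/q)$ be the mean value on~$\Z^n$ of the periodic function $\chi(x)\psi(\langle a,\Phi(x)\rangle/q)$, and let
\[ I_w(\gamma)=\int_{\R^n}w(x)\psi(\langle\gamma,\Phi(x)\rangle)\dd x. \]
We take $\eta=1/(8r+8)$ and $Q=P^\eta$. For large~$P$, the arcs which make up $\mathfrak M(Q)$ are disjoint, and their total measure is $\mathrm O(Q^{2r+1}P^{-Dr})$. On these arcs, splitting into residue classes and comparing sums with integrals gives
\begin{equation}\label{eq.major}
P^{-n}S(a/q+\gamma P^{-D})=G_\chi(a/q)I_w(\gamma)+\mathrm O(Q^2/P).
\end{equation}

\begin{lemm}\label{lemm.tails}
The series $\sum_{q,a}G_\chi(a/q)$ and the integral $\int I_w(\gamma)\dd\gamma$ converge absolutely. Moreover, there is $\delta>0$ such that, for all $Q\geq1$,
\[ \sum_{q,a}\ \int_{\max(q,\abs\gamma)>Q}\abs{G_\chi(a/q)I_w(\gamma)}\dd\gamma\ll Q^{-\delta}. \]
\end{lemm}

\begin{proof}
Given a large~$Q$, put $P=Q^{1/\eta}$. Since $Q^{2r+1}(Q^2/P)^{1/2}\leq1$, Proposition~\ref{prop.mean} and~\eqref{eq.major} imply
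\[ \sum_{q\leq Q}\sum_a\int_{\abs\gamma\leq Q}\abs{G_\chi(a/q)I_w(\gamma)}^{1/2}\dd\gamma\ll Q^\eps. \]
If $Q/2<\max(q,\abs\gamma)\leq Q$, then $a/q+\gamma P^{-D}$ does not belong to $\mathfrak M(P^{\eta/2})$, because the arcs are disjoint. In this range, Lemma~\ref{lemm.minor} and~\eqref{eq.major} give $G_\chi(a/q)I_w(\gamma)\ll Q^{-\delta'}$, for some $\delta'>0$. The range therefore contributes $\mathrm O(Q^{\eps-\delta'/2})$. Summing over dyadic ranges proves the estimate.

To separate the two factors, take first $\chi=1$, for which $G_\chi(0)=1$, and then a function~$w$ with $I_w(0)\neq0$.
\end{proof}

\subsection{Application of the circle method}

\subsubsection{Local densities}\label{sec.densities}
For $f\in\Z^r$ and $t\in\R^r$, define
\begin{align*}
\mathfrak S_\chi(f)&=\sum_{q,a}G_\chi(a/q)\psi(-\langle a,f\rangle/q),\\
\mathfrak J_w(t)&=\int_{\R^r}I_w(\gamma)\psi(-\langle\gamma,t\rangle)\dd\gamma.
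\end{align*}
Both are bounded, by Lemma~\ref{lemm.tails}. By Fourier inversion, $\mathfrak J_w$ is the continuous density of the measure $\Phi_*(w\dd x)$. By orthogonality and the Chinese remainder theorem, $\mathfrak S_1(f)$ is the absolutely convergent product of the densities
\[ \sigma_p(f)=\lim_{k\to\infty}p^{-k(n-r)}\#\{x\bmod p^k\,;\,\Phi(x)\equiv f\bmod p^k\}. \]

A solution of $\Phi(x)=f$ is called \emph{nonsingular} if $\mathrm d\Phi_x$ is surjective. By Hensel's lemma, $\sigma_p(f)>0$ if there is a nonsingular solution in~$\Z_p^n$. By the implicit function theorem, $\mathfrak J_w(t)>0$ if $w$ is nonnegative and is positive at a nonsingular real solution of $\Phi(x)=t$.

\begin{theo}\label{theo.main}
Let $\mathscr Y$ be a flat projective $\Z$-scheme whose generic fiber~$Y$ is smooth of pure dimension $d\geq1$. Let $\mathscr L$ be a line bundle on~$\mathscr Y$ which is ample on~$Y$, and put $V_m=\mathrm H^0(\mathscr Y,\mathscr L^m)$.

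Let $F_1,\dots,F_R$ be forms of degree $D\geq2$ in $N$ variables, with coefficients in~$V_e$. Set
\[ N_0=R\Big(2^DR\prod_{j=2}^D(j^{d+1}+1)\Big)^{D-1}+d, \]
and assume that $\mathfrak b(F)\geq N_0$. This holds if the $F_j$ define a smooth subscheme of codimension~$R$ in $Y\times\P^{N-1}$ and $N\geq N_0+R+d-1$.

Then, for every sufficiently large~$m$, there is $\delta>0$ with the following property. Put $n=N\rk V_m$ and $r=R\rk V_{Dm+e}$. For every $w\in\mathscr C_c^\infty(V_m^N\otimes\R)$ and every periodic function~$\chi$ on~$V_m^N$,
\[ \sum_{\substack{x\in V_m^N\\F(x)=f}}\chi(x)w(x/P)=\mathfrak S_\chi(f)\,\mathfrak J_w(f/P^D)\,P^{n-Dr}+\mathrm O(P^{n-Dr-\delta}) \]
as $P\to\infty$, uniformly in $f\in V_{Dm+e}^R$.
\end{theo}

\begin{proof}
The assertion about smooth subschemes is Lemma~\ref{lemm.smooth}. We evaluate~\eqref{eq.circle}, with $Q=P^\eta$ as above.

By Lemma~\ref{lemm.minor} and Proposition~\ref{prop.mean}, the complement of $\mathfrak M(Q)$ contributes
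\[ \ll P^{(n-\delta')/2}\int_{[0,1]^r}S^*(\alpha)^{1/2}\dd\alpha\ll P^{n-Dr-\delta'/2+\eps}, \]
for some $\delta'>0$. On $\mathfrak M(Q)$ we insert~\eqref{eq.major}. Its error term contributes $\mathrm O(P^{n-Dr-1}Q^{2r+3})$, and $Q^{2r+3}\leq P^{1/2}$. Finally, by Lemma~\ref{lemm.tails}, the sum over~$q$ and the integral over~$\gamma$ can be completed with an error $\mathrm O(P^{n-Dr}Q^{-\delta''})$, for some $\delta''>0$.
\end{proof}

\subsubsection{Equidistribution}\label{sec.equi}
Fix~$f$. The linear forms $w\mapsto\mathfrak J_w(0)$ and $\chi\mapsto\mathfrak S_\chi(f)$ are positive. They therefore define a Radon measure $\tau_\infty$ on~$\R^n$ and a measure $\tau_f$ on $\prod_p\Z_p^n$.

Give the mass $P^{Dr-n}$ to each point $(x/P,x)$, where $x\in\Z^n$ and $\Phi(x)=f$. By Theorem~\ref{theo.main}, the resulting measures converge vaguely to $\tau_\infty\otimes\tau_f$. In particular, one obtains a local--global principle: if $\Phi$ has a nonsingular real zero, and if $\Phi(x)=f$ has a nonsingular solution in every~$\Z_p^n$, then $F(x)=f$ has a solution in~$V_m^N$.

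\subsubsection{Sections of bounded height}
Assume from now on that $Y$ is geometrically connected. Let $\mathscr X\subset Y\times\P^{N-1}$ be defined by the~$F_j$. Consider the sections of $\mathscr X\to Y$, defined over~$\Q$, which pull back $\mathscr O(1)$ to~$L^m$. They correspond, up to sign, to the primitive vectors $x\in V_m^N$ such that $\Phi(x)=0$ and whose components have no common zero on~$Y$. Fix a norm on $V_m^N\otimes\R$, and define the height of the section as the norm of~$x$.

\begin{coro}\label{coro.sections}
Under the hypotheses of Theorem~\ref{theo.main}, and for all large~$m$, the number of these sections of height $\leq P$ is
\[ \big(\Theta+\mathrm o(1)\big)P^{n-Dr},\qquad\Theta=\frac{\tau_\infty(\mathrm B)}{2\zeta(n-Dr)}\prod_p\sigma_p(0), \]
where $\mathrm B$ is the unit ball of the chosen norm and $\zeta$ is Riemann's zeta function.
\end{coro}

\begin{proof}
We have $N\geq N_0>K$, so $N>RD^{d+1}$ and $N>4d$. In particular, $n-Dr\geq2$ for large~$m$.

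The measure~$\tau_\infty$ is homogeneous of degree $n-Dr$, so the boundary of~$\mathrm B$ has measure zero. By~\ref{sec.equi}, the number of integral zeros of~$\Phi$ in $P\mathrm B$ is $(\tau_\infty(\mathrm B)\mathfrak S_1(0)+\mathrm o(1))P^{n-Dr}$. M\"obius inversion gives the stated formula for the primitive zeros, up to sign. It remains to show that the zeros~$x$ whose components vanish at a common point of~$Y(\C)$ are negligible.

Put $\rho=P^{-1/2}$ and choose a $\rho$-dense subset of~$Y(\C)$ with $\mathrm O(\rho^{-2d})$ elements. For each such zero~$x$, there is a point~$y$ of this subset with $\abs{x_i(y)}\ll\rho P$ for all~$i$. For large~$m$, the line bundle~$L^m$ is globally generated. The real or the imaginary part of the evaluation at~$y$ then gives a linear form~$\ell_y$ of norm~$1$ on $V_m\otimes\R$ such that $\abs{\ell_y(s)}\ll\abs{s(y)}$, uniformly in~$y$.

For suitable nonnegative functions $w\in\mathscr C_c^\infty(\R^n)$ and $\phi\in\mathscr C_c^\infty(\R)$, the number of zeros attached to~$y$ is at most $\int\abs{S_y(\alpha)}\dd\alpha$, where
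\[ S_y(\alpha)=\sum_xw(x/P)\prod_{i=1}^N\phi\Big(\frac{\ell_y(x_i)}{\rho P}\Big)\psi(\langle\alpha,\Phi(x)\rangle). \]
Trivially, $S_y(\alpha)\ll\rho^NP^n$. Fourier inversion for~$\phi$ shows that also $S_y(\alpha)\ll S^*(\alpha)$. Take the geometric mean of these two bounds and apply Proposition~\ref{prop.mean}. Summing over~$y$, we obtain
\[ \mathrm O\big(\rho^{N/2-2d}P^{n-Dr+\eps}\big) \]
zeros in all. This is negligible, since $N>4d$.
\end{proof}

\begin{rema}
A complete intersection of $r$ hypersurfaces of degree~$D$ in~$\P^{n-1}$ has anticanonical class $\mathscr O(n-Dr)$. When $\Theta>0$, Corollary~\ref{coro.sections} thus expresses linear growth in the anticanonical height on the space of sections.
\end{rema}

\subsubsection{Positivity of the constant}
We end with the case of a constant family, in which the sections are the morphisms from~$Y$ to a fixed variety. Put
\[ t=(D-1)s_D,\qquad J=R\binom{t+D-2}{D-1}. \]

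\begin{prop}\label{prop.positive}
In Corollary~\ref{coro.sections}, assume that $e=0$ and that the $F_j$ define a smooth complete intersection $X\subset\P^{N-1}_\Q$. Let $v$ be a place of~$\Q$. If the $F_j$ vanish on a subspace $E\subset\Q_v^N$ of dimension $J+R-1$, then $\Phi$ has a nonsingular zero over~$\Q_v$.

Consequently, if $N$ is large enough in terms of $D$, $R$ and~$d$, then $\Theta>0$ for all large~$m$ as soon as such a subspace exists over~$\R$. It does exist if $D$ is odd.
\end{prop}

\begin{proof}
We first claim that, for some choice of $h_{i,l}\in V_m$, with $2\leq i\leq D$ and $1\leq l\leq s_D$, the linear map
\[ (h_{1,l})_l\longmapsto G=\sum_lh_{1,l}h_{2,l}\cdots h_{D,l} \]
from $V_m^{s_D}$ to $V_{Dm}$ has rank~$r_D$.

Suppose not, and let all the $h_{i,l}$ be independent Gaussian vectors of width~$P$. Condition on those with $i\geq2$; with probability $\gg1$, they have size $\mathrm O(P)$. The vector~$G$ then lies in a proper subspace, and with probability $\gg1$ it has size $\mathrm O(P^D)$. So it takes some value with probability $\gg P^{-D(r_D-1)}$. Its conditional characteristic function is positive, so that $0$ is its most likely value. Hence
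\[ \int b_D(\alpha;P)^{s_D}\dd\alpha=\Prob(G=0)\gg P^{-D(r_D-1)}, \]
contrary to Proposition~\ref{prop.products}. This proves the claim.

There are thus $u_1,\dots,u_t\in V_m$ such that the groups $u^IV_m$ span $V_{Dm}\otimes\Q$, where $u^I$ runs over the monomials of degree $D-1$ in the~$u_i$.

Next, we find $z_1,\dots,z_t\in E$ such that the $J$ linear forms $\Gamma_j(\,\cdot\,,z^I)$ on~$\Q_v^N$ are independent. Here $z^I$ stands for the sequence of $D-1$ vectors given by the monomial~$I$. Over an algebraic closure of~$\Q_v$, a given nontrivial relation $(c_{j,I})$ defines a cone in~$E^t$. Choose scalars $\lambda_1,\dots,\lambda_t$ such that the numbers $\sum_Ic_{j,I}\lambda^I$ are not all zero, and intersect this cone with the subspace $\{(\lambda_1x,\dots,\lambda_tx)\,;\,x\in E\}$. The intersection is contained in a set of the form~\eqref{eq.sing}. Such a set has dimension at most $R-1$, by the proof of Lemma~\ref{lemm.smooth}, in which the derivatives along~$Y$ are now zero. The cone therefore has codimension at least~$J$. The relations form a projective space of dimension $J-1$, so a general point of~$E^t$ satisfies none of them.

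Put $x=\sum u_iz_i$. Then $\Phi(x)=0$, and the $j$th component of $\mathrm d\Phi_x(x')$ is
\[ \sum_I\frac{u^I}{I!}\,\Gamma_j(x',z^I). \]
As $x'$ varies, the elements $\Gamma_j(x',z^I)$ of $V_m\otimes\Q_v$ can be prescribed arbitrarily. Hence $\mathrm d\Phi_x$ is surjective.

For the last assertions, Brauer's theorem~\cite{brauer} provides the subspace~$E$ over every~$\Q_p$, as soon as $N$ is large in terms of $D$, $R$ and $\dim E$. For odd~$D$, Birch's theorem~\cite{birch57} provides it over~$\Q$. A nonsingular zero can be scaled so as to lie in~$\Z_p^n$, or in the interior of~$\mathrm B$. The positivity of~$\Theta$ then follows from~\ref{sec.densities}.
\end{proof}

\end{document}
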